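# Nested Spatially Coupled LDPC Codes with Optimal Decoding Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Low-density parity-check (LDPC) codes are presented that operate within $\varepsilon$ of the capacity of any binary memoryless symmetric channel and are encoded and decoded with $O(\log(1/\varepsilon))$ operations per bit. Khandekar and McEliece conjectured in 2001 that message-passing decoding costs $(1/\varepsilon)\log(1/\varepsilon)$ per bit on typical channels, with the erasure channel as an exception. We show that the logarithmic cost known for the erasure channel is attainable on every symmetric channel. The number of edges in our codes meets the known lower bound, including its leading constant, and the decoder sends asymptotically three messages per edge. The codes are obtained by nesting spatially coupled codes with sub-block locality, so that each sub-block is itself a coupled code.

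## 1. Introduction

LDPC codes under message-passing decoding approach the capacity of every binary memoryless symmetric (BMS) channel [1]. A basic question is how much work per bit this takes when the gap to capacity is $\varepsilon$. The Tanner graph must have $\Omega(\log(1/\varepsilon))$ edges per bit [2]–[4]. On the binary erasure channel (BEC) this much work also suffices, because a message changes only once, from erased to known [5]. On other channels, soft messages are refined again and again, and the number of iterations is expected to grow like $1/\varepsilon$.

Khandekar and McEliece [6] accordingly conjectured that, on typical channels, the encoding complexity per bit scales like $\log(1/\varepsilon)$ and the decoding complexity like $(1/\varepsilon)\log(1/\varepsilon)$. See also [3], [7]. In this paper we determine the decoding complexity for LDPC codes, and find that the factor $1/\varepsilon$ can be removed.

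Our starting point is the sub-block locality of Ram and Cassuto [8]. Their spatially coupled codes have two kinds of checks: *local checks*, which make each sub-block a codeword of a smaller code, and *coupling checks*, which join nearby sub-blocks. Their *semi-global* decoder recovers a target sub-block by its local checks, aided by fixed messages that its neighbors send in one direction. We apply this structure recursively. Each level of coupling slightly improves the channel seen by the local code, wastes almost no rate, and never has to revise a message.

### 1.1. Contributions

Let $W$ be a BMS channel of capacity $C\in(0,1)$, and let $g(W)=\mathbb E\tanh^2(\lambda/2)$, where $\lambda$ is its log-likelihood ratio (LLR). Our main result, Theorem 9, gives LDPC codes of rate $C-\varepsilon$ with exponentially small block error probability and
$$
(1+o(1))\,\frac{1-C}{\ln(1/g(W))}\,\ln\frac1\varepsilon \tag{1}
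$$
edges per bit, where $o(1)\to0$ as $\varepsilon\to0$. The encoder uses one XOR per edge. The decoder sends at most $3+o(1)$ messages per edge, each computed with a constant number of operations.

No parity-check matrix with this performance has asymptotically fewer edges than (1). The theorem therefore proves the upper bounds conjectured in [6], and shows that the conjectured decoding cost is not the true order. With a larger constant, one ensemble serves all BMS channels of capacity at least $C$.

Section 2 collects the background. Section 3 defines one level of coupling, and Section 4 gives its decoder and an exact density evolution. Section 5 assembles the levels and proves the main result. Section 6 shows that the result survives rounding of the messages to finite precision.

As in [6], the block length tends to infinity for each fixed $\varepsilon$. Our codes are very long and their decoder is highly sequential. We make no claim about latency or short lengths.

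### 1.2. Related Work

The lower bound on the number of edges originates with Gallager [2]. It was developed by Sason and Urbanke [3] and by Wiechman and Sason [4]. Sason and Wiechman [7] proved that $\Omega(1/\varepsilon)$ iterations are needed for broad classes of ensembles on the BEC. That bound counts parallel rounds, whereas we count messages, so there is no conflict.

Spatially coupled LDPC codes achieve capacity under belief propagation [1], [9], and windowed decoding reduces their complexity [10]. With punctured bits, capacity can be reached with bounded complexity on the BEC [11], and on graphs of fixed degrees on BMS channels [12]. To our knowledge, not even the conjectured $O((1/\varepsilon)\log(1/\varepsilon))$ bound on the total work had been proved for LDPC codes on general BMS channels.

Polar codes [13] attain logarithmic complexity per bit [14], and pruning lowers their cost further [15]. They are not LDPC codes, and our optimality statement concerns LDPC codes only. We borrow from [13] the use of the chain rule with successive decisions, and the repeated squaring of the Bhattacharyya parameter.

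The closest constructions to a single level of ours are Elias's products of single parity checks [16], which Coşkun et al. decode by successive cancellation [17]. Staggering sub-blocks so that they all see the same mixture of channels is used in universal polar codes [18]. Our innermost code comes from Sipser and Spielman [19], [20]. The main new element is the design in Section 5, in which bits that are almost decoded share their checks with fresh bits. The fresh bits absorb the redundancy that would otherwise be wasted.

## 2. Preliminaries

### 2.1. BMS Channels

We identify a BMS channel $W$ with the law of its LLR $\lambda$ under input $0$. Under input $x$ the LLR is distributed as $(-1)^x\lambda$. With $p=1/(1+e^{|\lambda|})$ and $h$ the binary entropy function, put
$$
H(W)=\mathbb E\,h(p),\qquad Z(W)=\mathbb E\,2\sqrt{p(1-p)},\qquad g(W)=\mathbb E(1-2p)^2 .
$$
The capacity is $1-H(W)$. All three functionals are linear under mixtures of channels.

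For independent LLRs $\lambda\sim V$ and $\lambda'\sim W$, let $V\circledast W$ be the law of $\lambda+\lambda'$. Let $V\boxtimes W$ be the law of
$$
\lambda\boxplus\lambda'=2\tanh^{-1}\big(\tanh(\lambda/2)\tanh(\lambda'/2)\big).
$$

**Fact 1.** For all BMS channels $V$ and $W$:

(a) $H(V\circledast W)+H(V\boxtimes W)=H(V)+H(W)$.

(b) $g(V\boxtimes W)=g(V)g(W)$, $\;Z(V\circledast W)=Z(V)Z(W)$, and $Z(V\boxtimes W)\le Z(V)+Z(W)$.

(c) $g(W)/(2\ln2)\le 1-H(W)\le g(W)\le 1-H(W)^2$, and $\Pr(\lambda\le0)\le Z(W)\le\sqrt{H(W)}$.

(d) $H(V\circledast W)\le H(W)$, and $(g+2H)(V\circledast W)\le(g+2H)(W)$.

Parts (a) and (b) are standard [21, Ch. 4]. Part (c) follows from Jensen's inequality, the bounds $4p(1-p)\le h(p)\le2\sqrt{p(1-p)}$, and the expansion
$$
1-h\Big(\frac{1-d}2\Big)=\frac1{2\ln2}\sum_{j\ge1}\frac{d^{2j}}{j(2j-1)} .
$$
For (d), note that the posterior mean of $(-1)^X$ is a martingale as observations are added, and that the terms with $j\ge2$ sum to a convex function of $d$. Hence the increase of $g$ is at most $2\ln2<2$ times the decrease of $H$.

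### 2.2. LDPC Codes and Their Complexity

By LDPC codes we mean codes given by parity checks whose weights are bounded independently of the length, with all bits transmitted. An *edge* is a one in the parity-check matrix. A bit is *frozen* if it has a check of weight one.

A parity-check matrix is *triangular* if its bits can be ordered so that different checks have different last bits. Such a code is encoded with at most one XOR per edge.

Decoding complexity counts messages and operations on LLRs. The following known bound is our benchmark.

**Proposition 2** ([2]–[4]). *Let $W$ have capacity $C\in(0,1)$. Consider linear codes of length $n\to\infty$ and rate at least $C-\varepsilon$ whose block error probability on $W$ tends to zero. Every parity-check matrix for these codes has at least*
$$
\left(\frac{1-C}{\ln(1/g(W))}\,\ln\frac{1-C}{2\varepsilon\ln2}-o_n(1)\right)n
$$
*edges.*

*Proof.* See Appendix A. ∎

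The innermost local code removes a very small fraction of residual errors.

**Lemma 3.** *There are absolute constants $c_0\in(0,1)$ and $c_1$ with the following property. For every $\varepsilon\in(0,1)$ and all large $n$, there is a triangular LDPC code of length $n$ and rate at least $1-\varepsilon/8$, with at most $c_1n$ edges. It has a bit-flipping decoder that uses at most $c_1n$ operations and corrects any $c_0\varepsilon^2n$ errors.*

*Proof.* See Appendix B. ∎

## 3. Nested Sub-Blocked Codes

A local code will see different channels on different bits. We therefore design codes for lists of channels.

### 3.1. Profiles and Schemes

**Definition 4.** A *profile* $P$ is a finite list of *classes* $(a_i,W_i)$, where the *size* $a_i$ is a positive rational and $W_i$ is a BMS channel. We write $|P|=\sum_i a_i$. The *total entropy* of class $i$ is $a_iH(W_i)$.

A *scheme* for $P$ with *dimension* $\kappa$ and *cost* $\Lambda$ consists of a random triangular code and a decoder for each of infinitely many *scales* $N$, such that:

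1. The code has $a_iN$ bits of class $i$, dimension at least $\kappa N$, and at most $\Lambda N$ edges.
2. Let the $\lambda_v$ be independent of one another and of the code, with $\lambda_v\sim W_i$ when $v$ is in class $i$. With probability $1-e^{-\Omega(N)}$, the decoder maps $((-1)^{x_v}\lambda_v)_v$ to $x$ for every codeword $x$.

We shall transform a profile step by step into one handled by Lemma 3. Each step turns a scheme for the new profile into a scheme for the old one, so the code is built in the reverse order. Two of the three steps are bookkeeping.

- A *split* replaces $(a+a',W)$ by $(a,W)$ and $(a',W)$.
- A *merge* replaces $(a,V)$ and $(a',W)$ by $\big(a+a',\frac{aV+a'W}{a+a'}\big)$.

Both preserve the sum of the total entropies.

**Lemma 5.** *If $P'$ is obtained from $P$ by a split or a merge, then a scheme for $P'$ gives a scheme for $P$ with the same dimension, cost and decoder.*

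*Proof.* For a split, use the same code. For a merge, assign the bits of the two old classes to the positions of the merged class by a uniformly random bijection.

The LLRs at these positions are then distributed as independent samples from the mixture, conditioned on exactly $aN$ of them coming from $V$. This is the most likely value of a binomial count, so the conditioning event has probability at least $1/((a+a')N+1)$. The failure probability thus grows by a factor $O(N)$ and remains $e^{-\Omega(N)}$. ∎

### 3.2. A Coupling Layer

The third step adds checks. Choose from $P$ an ordered list of $K\ge2$ classes of equal size $\rho$, with channels $W_1,\dots,W_K$. We call them *roles* $1,\dots,K$. Put
$$
V_j=W_j\boxtimes W_{j+1}\boxtimes\cdots\boxtimes W_K .
$$
A *layer* removes role $K$ from the profile and, for $j<K$, replaces the channel of role $j$ by
$$
W_j'=W_j\circledast V_{j+1}. \tag{2}
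$$
The other classes are unchanged. Call the new profile $P'$.

**Construction 1 (one layer).** Let $\mathcal C'$ be the code of a scheme for $P'$ at scale $N$, and let $L\ge1$. Take $L+K-1$ sub-blocks, each having $a_iN$ bits of every class $i$ of $P$. Denote by $x^{(z)}_{j,u}$ the $u$-th bit of role $j$ in sub-block $z$.

- *Local checks.* For $z\le L$, the bits of sub-block $z$ outside role $K$ form a codeword of $\mathcal C'$. For $z>L$, these bits are frozen.
- *Coupling checks.* For $1\le z\le L+K-1$ and $1\le u\le\rho N$,
$$
\sum_{j=1}^K x^{(z-K+j)}_{j,u}=0\pmod 2,
$$
where terms with a sub-block index below $1$ are omitted.

The coupling checks of the layer are pairwise disjoint, and each contains at most one bit of any sub-block. Each ends in its own bit of role $K$, which lies in no local check. Ordering the bits by sub-block shows that the code is triangular.

## 4. Semi-Global Decoding

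Every bit stores a current LLR $\ell_v$. The decoder of Construction 1 has two phases. Write $v_1,\dots,v_K$ for the bits of a coupling check, indexed by role.

*Helper phase.* Every bit in a coupling check sends its LLR to that check. In one backward pass, the check computes
$$
s_j=\ell_{v_{j+1}}\boxplus\cdots\boxplus\ell_{v_K}\qquad(j<K).
$$

*Target phase.* The sub-blocks $z=1,\dots,L+K-1$ become the target in turn. Each check keeps the parity $\pi$ of the decisions that it has received.

1. If $z\le L$, each bit of role $j<K$ in the target receives $(-1)^\pi s_j$ from its check and adds it to its LLR. The decoder of $\mathcal C'$ is then run on the target. If $z>L$, the frozen bits are set to zero.
2. Each bit of role $K$ in the target receives $\pi$ and adopts it as its decision.
3. The bits of the target send their decisions to their coupling checks.

Thus a target receives soft information from the right and decisions from the left. Each coupling edge carries at most three messages and causes $O(1)$ operations. LLRs are updated in place, so a layer does no work on bits outside its checks.

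### 4.1. Density Evolution

The update (2) is exact at finite length.

**Lemma 6.** *If $P'$ has a scheme with dimension $\kappa'$ and cost $\Lambda'$, then Construction 1 gives a scheme for $P$ with dimension $(1-K/L)\kappa'$ and cost $\Lambda'+K\rho+K|P|/L$.*

*Proof.* The new scale is $(L+K-1)N$. The dimension is $L$ times that of $\mathcal C'$. There are at most $L\Lambda'N$ edges in the copies of $\mathcal C'$, at most $K\rho N(L+K-1)$ coupling edges, and at most $K|P|N$ frozen bits. This gives the stated parameters.

Let the input be $\ell_v=(-1)^{x_v}\lambda_v$ for a codeword $x$. Fix $z\le L$ and suppose that all earlier decisions are correct. For a bit $v_j$ of the target with $j<K$, its check gives
$$
\pi+x_{v_{j+1}}+\dots+x_{v_K}=x_{v_j}\pmod 2 .
$$
Its updated LLR is therefore $(-1)^{x_{v_j}}\lambda'_{v_j}$, where
$$
\lambda'_{v_j}=\lambda_{v_j}+\big(\lambda_{v_{j+1}}\boxplus\cdots\boxplus\lambda_{v_K}\big).
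$$
For the other bits of $\mathcal C'$, put $\lambda'_v=\lambda_v$.

The variables $\lambda'_v$ of the target do not depend on $x$ or on $\mathcal C'$, and they have the laws listed in $P'$. They are independent, because different bits of the target lie in different, disjoint checks. Hence, with probability $1-e^{-\Omega(N)}$, the decoder of $\mathcal C'$ is correct on $((-1)^{x_v}\lambda'_v)_v$ for every $x$.

A union bound makes this hold for all $L$ targets. Induction on $z$ then shows that all decisions are correct, including those on frozen bits and on role $K$. ∎

### 4.2. Entropy Balance

By Fact 1(a), for $j<K$,
$$
H(W_j)-H(W_j')=H(V_j)-H(V_{j+1}).
$$
The removed role has entropy $H(W_K)=H(V_K)$. Summing, for every $j$,
$$
\text{the total entropy of roles } j,\dots,K\text{ decreases by }\rho H(V_j). \tag{3}
$$
In particular, each check removes $H(V_1)$ bits of entropy. It is almost lossless when its parity is almost unpredictable from the incoming LLRs.

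**Example 1.** Let $K=3$, and let all roles have the BEC with erasure probability $1/2$. Then $W_1'$ and $W_2'$ are BECs with erasure probabilities $3/8$ and $1/4$. The entropy per check drops from $3/2$ to $5/8$. The difference is $7/8=H(V_1)$, so the check wastes $1/8$ of a bit.

## 5. Performance Analysis

As a class becomes reliable, short checks on it become predictable, and hence wasteful. Lengthening them would cost too many edges. Instead, we begin each check with $k$ bits of a *reserve* class that is still close to the original channel. These bits make the parity unpredictable. By (3), they absorb the information that the *working* class cannot use. The reserve class later becomes the working class and profits from this head start.

### 5.1. Stages

Fix $k\ge1$. Let $A=(a,W_A)$ with $a\le1$ be the working class, and let $B=(1,W_B)$ be the reserve class. For an integer $m\ge1$ and a rational $\sigma>0$ with $m\sigma\le a$, an *$(m,\sigma)$-stage* is the following sequence of steps.

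1. Split from $A$ a total of $km$ pieces, each of size $\rho=\sigma/k$.
2. Repeat $k$ times: split $k$ pieces of size $\rho$ from $B$; apply a layer whose first $k$ roles are these pieces and whose last $m$ roles are unused pieces of $A$; merge all parts of $B$.
3. Merge all remaining parts of $A$.

Step 2 is possible because $k\rho=\sigma\le1$. We say that the stage uses $\sigma$ checks. It reduces the size of $A$ by $\sigma$ and leaves the size of $B$ unchanged. Its coupling edges add $(k+m)\sigma$ to the cost.

**Lemma 7.** *An $(m,\sigma)$-stage has the following effects.*

1. *The total entropy of $A$ decreases by $\sigma H(W_A^{\boxtimes m})\ge\sigma(1-g(W_A)^m)$.*
2. *Each of its layers decreases the combined total entropy of $A$ and $B$ by at least $\rho(1-g(W_B)^k)$, where $W_B$ is the reserve channel just before that layer.*
3. *Neither $H(W_B)$ nor $(g+2H)(W_B)$ increases in any layer.*
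4. *If $m\ge2$ and $m\sigma=a$, the new working channel has Bhattacharyya parameter at most $mZ(W_A)^2$. If $m=1$, the working channel is unchanged.*

*Proof.* Parts 1 and 2 follow from (3) with $j=k+1$ and $j=1$, respectively, together with $1-H\le g$ and the multiplicativity of $g$. Part 3 follows from Fact 1(d) and linearity under mixtures.

In the first case of part 4, the new channel is the uniform mixture of $W_A\circledast W_A^{\boxtimes i}$ over $1\le i<m$, and Fact 1(b) applies. If $m=1$, the stage only removes bits from $A$. ∎

### 5.2. A Capacity-Approaching Construction

Fix $C,\gamma\in(0,1)$ and write $\bar C=1-C$. We design for the family
$$
\mathcal W(C,\gamma)=\{W:\ H(W)\le\bar C,\ \ (g+2H)(W)\le\gamma+2\bar C\}.
$$
It contains every channel of capacity $C$ with $g(W)\le\gamma$. If $\gamma=1-\bar C^2$, it contains every channel of capacity at least $C$, because $g+2H\le1-H^2+2H$ and the right side increases with $H$.

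Let $0<\varepsilon\le C/2$. Let $q$ be an integer with $q\ge36/(C\bar C)$ and $\gamma+12/q<1$. Put
$$
\Delta=\frac4q,\qquad \eta=\frac{C}{256q^2},\qquad m_*=\lceil\eta^{-2}\ln q\rceil,\qquad J=\lceil2m_*/C\rceil,
$$
$$
k=\left\lceil\frac{\ln(8/\varepsilon)}{\ln(1/(\gamma+3\Delta))}\right\rceil,\qquad G=\lceil16/\varepsilon\rceil .
$$
Let $T$ be the least positive integer with $4^{-2^T}\le c_0\varepsilon^2/4$. Finally, choose rationals
$$
a_1\in\Big[1-\frac{3\Delta}{\bar C},\,1-\frac{2\Delta}{\bar C}\Big],\qquad b\in\Big[\bar C-\frac3q,\,\bar C-\frac2q\Big],\qquad \tau\in\Big[\bar C+\frac\varepsilon4,\,\bar C+\frac\varepsilon3\Big].
$$
These choices give $a_1-\tau\ge C-C/3-C/6=C/2$.

**Construction 2 (nested code).** Start with the single class $(a_1+G,W)$. Split it into a class $A_1$ of size $a_1$ and classes $A_2,\dots,A_{G+1}$ of size $1$. For $i=1,\dots,G$, perform a *round* with working class $A_i$ and reserve class $A_{i+1}$. A round has three parts.

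- *Reduction.* Apply $J$ stages with parameters $(m_*,b/J)$.
- *Squaring.* For $t=0,\dots,T-1$, apply an $(m_t,a/m_t)$-stage, where $m_t=2^tq$ and $a$ is the current size of the working class.
- *Completion.* Apply one stage with $m=1$ that brings the number of checks in the round to exactly $\tau$.

After the last round, merge $A_1,\dots,A_G$ and protect them by the code of Lemma 3. Freeze the bits of $A_{G+1}$.

The first two parts of a round use at most $b+2/q<\tau$ checks, so the completion is well defined. The working class always has size at least $a_1-\tau\ge C/2$, and $m_*b/J\le C/2$. Hence every stage is permitted. The construction depends only on the sizes of the classes, and not on $W$.

**Lemma 8.** *Let $W\in\mathcal W(C,\gamma)$. At the start of every round, the working class has total entropy at most $\bar C-\Delta$. At the end of the round, its channel has Bhattacharyya parameter at most $c_0\varepsilon^2/2$.*

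*Proof.* We first prove the entropy bound by induction on the round. For $A_1$ it holds because $a_1H(W)\le\bar C-2\Delta$.

Assume the bound for the working class $A$ of some round. The reserve class $B$ starts with the channel $W$. We must show that it ends with $H(W_B)\le\bar C-\Delta$. If this inequality holds at any point of the round, it persists by Lemma 7(3).

Otherwise, $H(W_B)>\bar C-\Delta$ throughout the round. By Lemma 7(3) and the definition of $\mathcal W(C,\gamma)$,
$$
g(W_B)\le\gamma+2\bar C-2H(W_B)\le\gamma+3\Delta ,
$$
so $g(W_B)^k\le\varepsilon/8$ throughout. By Lemma 7(2), the combined total entropy of $A$ and $B$ at the end of the round is at most
$$
(\bar C-\Delta)+\bar C-\tau(1-\varepsilon/8)\le\bar C-\Delta-\varepsilon/8, \tag{4}
$$
where we used $\bar C+\varepsilon/4\le\tau\le1$. Since entropies are nonnegative, the same bound holds for $B$ alone. This completes the induction.

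We now follow the working class through the round. Let $E$ be its total entropy, which never increases. If $E>\eta$ at the start of a reduction stage, then $H(W_A)>\eta$, because the class has size at most $1$. Fact 1(c) gives
$$
g(W_A)^{m_*}\le(1-\eta^2)^{m_*}\le1/q .
$$
If this happens in all $J$ stages, Lemma 7(1) shows that $E$ decreases by at least
$$
b(1-1/q)\ge\bar C-4/q=\bar C-\Delta .
$$
In either case, $E\le\eta$ after the reduction. The class has size at least $C/2$, so the weaker bound $E\le2\eta$ already gives
$$
Z(W_A)\le\sqrt{H(W_A)}\le\sqrt{4\eta/C}=\frac1{8q}. \tag{5}
$$

Let $Z_t$ be the Bhattacharyya parameter after $t$ squaring stages, and put $u_t=2m_tZ_t$, with $m_t=2^tq$. By (5), $u_0\le1/4$. By Lemma 7(4),
$$
u_{t+1}=4m_tZ_{t+1}\le4m_t^2Z_t^2=u_t^2. \tag{6}
$$
Hence $Z_T\le u_T\le4^{-2^T}\le c_0\varepsilon^2/4$. The completion does not change the working channel. ∎

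### 5.3. Rate and Complexity

**Theorem 9.** *Fix $C,\gamma\in(0,1)$. For every $\varepsilon\in(0,C/2]$ there is a sequence of triangular LDPC ensembles of lengths $n\to\infty$, depending only on $C$, $\gamma$ and $\varepsilon$, with the following properties.*

1. *The rate is at least $C-\varepsilon$.*
2. *The number of edges is at most*
$$
(1+o(1))\,\frac{1-C}{\ln(1/\gamma)}\,\ln\frac1\varepsilon\cdot n,
$$
*where $o(1)\to0$ as $\varepsilon\to0$.*
3. *Encoding takes at most one XOR per edge. Decoding takes at most three messages and $O(1)$ operations per edge, plus $c_1n$ bit-flipping operations.*
4. *On every $W\in\mathcal W(C,\gamma)$, the average block error probability is at most $e^{-cn}$ for large $n$, where $c=c(C,\gamma,\varepsilon)>0$.*

*Proof.* Consider the final profile of Construction 2. By Lemma 8 and linearity, the merged class has Bhattacharyya parameter at most $c_0\varepsilon^2/2$. By Fact 1(c) and the Chernoff bound, the fraction of its bits with $\lambda_v\le0$ is at most $c_0\varepsilon^2$, except with probability $e^{-\Omega(N)}$.

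Hard decisions followed by the decoder of Lemma 3 therefore give a scheme for the final profile. The merged class has size at least $G(1-\tau)-1$, so this scheme has dimension at least $(1-\varepsilon/8)(G(1-\tau)-1)$. Its cost is $O(G)$ with an absolute constant.

Now undo the steps of Construction 2, using Lemmas 5 and 6. Their number does not depend on $N$. Choose $L$ so large that the factors $1-K/L$ have product at least $1-\varepsilon/8$ and the terms $K|P|/L$ have sum at most $1$. We obtain a scheme for the single class $(a_1+G,W)$. This proves part 4. Part 3 follows from Section 4 and Lemma 3.

The rate is at least
$$
\Big(1-\frac\varepsilon8\Big)^2\,\frac{G(1-\tau)-1}{G+1}\ \ge\ \Big(1-\frac\varepsilon8\Big)^2\Big(1-\tau-\frac\varepsilon8\Big)\ \ge\ C-\varepsilon .
$$

It remains to count edges. In one round, the reserve bits contribute $k\tau$ to the cost. The working bits contribute at most $m_*$ in the reduction, at most $1$ in each squaring stage, and at most $1$ in the completion. There are $G$ rounds and the initial class has size at least $G$. The number of edges per bit is therefore at most
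$$
k\tau+m_*+T+O(1).
$$
For fixed $q$, the number $m_*$ is constant and $T=O(\log\log(1/\varepsilon))$. The ratio of this bound to $\ln(1/\varepsilon)$ thus tends to
$$
\frac{\bar C}{\ln(1/(\gamma+12/q))}
$$
as $\varepsilon\to0$. Letting $q=q(\varepsilon)$ tend to infinity sufficiently slowly proves part 2. ∎

**Corollary 10.** *For every BMS channel $W$ of capacity $C\in(0,1)$, the least number of edges per bit of reliable LDPC codes of rate $C-\varepsilon$ is given by (1). It is attained by codes that are decoded with at most $3+o(1)$ messages per edge, and are encoded and decoded with $O(\log(1/\varepsilon))$ operations per bit.*

*Proof.* Fact 1(c) gives $0<g(W)<1$. Apply Theorem 9 with $\gamma=g(W)$, select from each ensemble a code that is at least as reliable as the average, and compare with Proposition 2. ∎

**Example 2.** For the binary symmetric channel with crossover probability $p$, we have $g(W)=(1-2p)^2$. At capacity $1/2$, where $p\approx0.11$, the coefficient of $\ln(1/\varepsilon)$ in (1) is about $1.01$.

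## 6. Finite-Precision Decoding

So far messages have been real numbers. We now show that this hides no polynomial dependence on $1/\varepsilon$.

Let $\theta=2^{-\beta}$. Represent an LLR by its sign and its error probability $p\in[0,1/2]$. To *round* it, raise $p$ to the nearest multiple $\tilde p\ge p$ of $\theta$. If $\tilde p>p$, also flip the sign with probability $(\tilde p-p)/(1-2p)$.

The new sign is wrong with probability exactly $\tilde p$, so rounding turns a BMS channel into another BMS channel. It does not increase $g$. By concavity, it increases $H$ by at most $h(\theta)$ and $Z$ by at most $2\sqrt\theta$.

**Proposition 11.** *Theorem 9 holds with a randomized decoder that rounds the channel LLRs and every updated LLR, with $\beta=O(\log(1/\varepsilon))$. All soft messages are then rational numbers of $\operatorname{polylog}(1/\varepsilon)$ bits.*

*Proof.* Let $K_{\max}$ be the largest weight of a coupling check. For slowly growing $q$, it is $\operatorname{polylog}(1/\varepsilon)$. A check computes its messages exactly from at most $K_{\max}$ rounded values, which gives the claim on message lengths.

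The random flips depend only on the magnitudes of the LLRs. Lemma 6 therefore holds with the rounded channels in place of (2), and it remains to check Lemma 8.

In one round, rounding adds at most $\zeta=(K_{\max}+2)h(\theta)$ to the combined total entropy of the two classes. This includes the rounding of their channel outputs. Choose $\theta=\varepsilon^{O(1)}$ so that
$$
\zeta\le\min\{\eta,\varepsilon/8\},\qquad \xi:=8m_T\sqrt\theta\le c_0\varepsilon^2/16 .
$$
Note that $\zeta\le\eta\le\Delta/4$. The proof of Lemma 8 changes as follows.

- The class $A_1$ starts with total entropy at most $\bar C-2\Delta+\zeta\le\bar C-\Delta$.
- If $H(W_B)$ ever falls to $\bar C-\Delta-\zeta$, it ends at most $\bar C-\Delta$. Otherwise $g(W_B)\le\gamma+2\Delta+4\zeta\le\gamma+3\Delta$ throughout. Then (4) holds with $\zeta$ added, and its right side is still at most $\bar C-\Delta$.
- After the reduction, $E\le\eta+\zeta\le2\eta$, so (5) holds.
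- Inequality (6) becomes $u_{t+1}\le u_t^2+\xi$. Since $u_0\le1/4$ and $\xi\le1/16$, induction gives $u_t\le4^{-2^t}+4\xi$. Hence $Z_T\le c_0\varepsilon^2/2$. ∎

## Appendix A. Proof of Proposition 2

Delete dependent checks, which only removes edges. Let $M\le(\bar C+\varepsilon)n$ checks remain, with weights $d_1,\dots,d_M$ and average weight $d$.

Let $X$ be uniform on $\{0,1\}^n$, let $Y$ be the channel output, and let $S$ be the syndrome of $X$. By channel symmetry and Fano's inequality, $H(X\mid Y,S)=o(n)$. Subadditivity of entropy, Fact 1 and convexity give
$$
\bar Cn-o(n)\le H(S\mid Y)\le\sum_{i=1}^M H(W^{\boxtimes d_i})\le M-\frac{M\,g(W)^d}{2\ln2}.
$$
Thus $M\ge\bar Cn-o(n)$ and $g(W)^d\le2\varepsilon\ln2/\bar C+o_n(1)$. The number of edges is $Md$, and the claim follows. ∎

## Appendix B. Proof of Lemma 3

We use two published results.

First, suppose that each of $n_0$ bits lies in $8$ checks of weight $r$, and that every nonempty set $S$ of at most $\mu n_0$ bits meets more than $6|S|$ checks. Then sequential bit flipping recovers any error of weight at most $\mu n_0/4$ from its syndrome [19]. Each flip reduces the number of unsatisfied checks and costs $O(r)$ operations. There are $8n_0/r$ checks, so the total work is $O(n_0)$ with an absolute constant.

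Second, Spielman [20] constructs systematic codes of rate $1/4$ for a sequence of lengths with consecutive ratio $2$. Each redundant bit is the sum of a bounded number of earlier bits. The codes are decoded in linear time from an absolute constant fraction of errors.

Put $r=\lceil1024/\varepsilon\rceil$ and $\mu=10^{-4}r^{-2}$. Let $n_0$ be the largest multiple of $r$ with $n_0(1+64/r)\le n$. Take $8$ independent uniform partitions of $n_0$ bits into groups of size $r$, and regard the groups as checks.

For a set of $s\le\mu n_0$ bits, expose its $8s$ edges one at a time. Each edge falls in a previously met check with conditional probability at most $2sr/n_0$. Expansion fails only if at least $2s$ edges do so. The probability that it fails for some set is therefore at most
$$
\sum_{1\le s\le\mu n_0}\Big(\frac{en_0}s\Big)^s2^{8s}\Big(\frac{2sr}{n_0}\Big)^{2s}\le\sum_{s\ge1}(1024\,e\,r^2\mu)^s<1 .
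$$
Fix partitions with the required expansion.

To encode $n_0$ message bits, compute their $8n_0/r$ parities. Pad the parities with frozen bits to an admissible length, and encode them with Spielman's code. This adds between $32n_0/r$ and $64n_0/r$ bits. Freeze any unused positions. The resulting code is triangular, has $O(n)$ edges, and has rate at least $1-\varepsilon/8$ for large $n$.

For a small enough absolute constant $c_0$, any $c_0\varepsilon^2n$ errors are within the correction radius of both components. Spielman's decoder recovers the parities, and bit flipping then recovers the message. ∎
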